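# Blow-up despite logistic damping in the fully parabolic Keller–Segel system, and the order of the critical damping rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fully parabolic Keller–Segel system with the standard quadratic logistic source has solutions that blow up in finite time, in every dimension $n\ge3$. For equal diffusivities, we show that the damping rate needed to prevent blow-up is of exact order $\sqrt n$. The lower bound comes from new self-similar solutions. The upper bound comes from a Gaussian monotonicity formula, which also locates the possible blow-up points when the damping varies in space.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain and $\tau>0$. Let $\kappa,\mu$ be Hölder continuous on $\overline\Omega$, with $\mu\ge0$. We consider

$$
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v)+\kappa(x)u-\mu(x)u^2,\\
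\tau v_t=\Delta v-v+u,
\end{cases}
\qquad \partial_\nu u=\partial_\nu v=0\ \text{ on }\partial\Omega. \tag{1.1}
$$

Nonnegative data in $C^0(\overline\Omega)\times W^{1,\infty}(\Omega)$ generate a unique nonnegative classical solution, which exists as long as $u$ stays bounded [1, 5]. If the maximal time $T$ is finite, the *blow-up set* $\mathcal B$ consists of those $x\in\overline\Omega$ for which $u$ is unbounded near $(x,T)$.

### Previous results

For $n=2$, every constant $\mu>0$ prevents blow-up [14]. Fuest, Lankeit and Mizukami [5] localized this result: for $n=2$ and $\tau=1$, one has $\mathcal B\subset\{\mu=0\}$.

For $n\ge3$, Winkler [18] proved boundedness in convex domains when $\tau=1$ and $\mu>n/4$. Jiang [8] extended this to all $\tau$. In general domains the known thresholds are larger or not explicit [22, 23]. For small $\mu>0$, global weak solutions exist [10] and large densities can emerge [20]. Without a source term, finite-time blow-up is due to Winkler [19].

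If the second equation is elliptic, $\mu\ge(n-2)/n$ gives global existence [17, 9]. Blow-up in parabolic–elliptic variants was proved for certain subquadratic sources by Winkler [21], for $\mu<(n-4)/n$ by Fuest [4], and for $\mu<1/3$ in $\mathbb R^3$ by Liu, Wang and Zhou [11].

For (1.1) itself, whether blow-up can occur for any constant $\mu>0$ is a long-standing question, recently listed as open in [16]. A talk abstract [12] announces work of Fuest, Lankeit and Mizukami on blow-up in chemotaxis-growth systems. It mentions the fully parabolic case but specifies neither the source term nor the dimension.

### New results

**Theorem 1 (blow-up).** *There are numbers $\mu_0(n,\tau)>0$, for $3\le n\le9$ and $\tau>0$, and absolute constants $c_0,C_0>0$ with the following properties. Call a number $m$ admissible if*

- **(A)** *$3\le n\le 9$ and $0\le m\le\mu_0(n,\tau)$, or*
- **(B)** *$\tau=1$ and $C_0\le m\le c_0\sqrt n$.*

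*(i) Let $x_1,\dots,x_N\in\Omega$ be distinct points with each $\mu(x_i)$ admissible. There are smooth nonnegative data whose solution blows up at a finite time $T$, with $\mathcal B=\{x_1,\dots,x_N\}$ and*

$$
u(x,t)=\frac{1+o(1)}{T-t}\,U_i\Big(\frac{x-x_i}{\sqrt{T-t}}\Big)\qquad\text{as }(x,t)\to(x_i,T),
$$

*where $U_i(y)\asymp(1+|y|^2)^{-1}$. Such data are dense among the nonnegative pairs in $L^p\times W^{1,q}$ for $1\le p<n/2$ and $1\le q<n$.*

*(ii) Let $\Omega$ be a ball of any dimension $n\ge4$, and let $\kappa$ and $\mu\le\mu_0(3,\tau)$ be constant. Then some solution with smooth nonnegative data blows up in finite time, exactly on an $(n-3)$-dimensional sphere.*

**Theorem 2 (regularity).** *Let $\tau=1$, $n\ge3$, and*

$$
\bar\mu_n=\begin{cases}n/8,&n\le8,\\ \sqrt{n/2}-1,&n\ge8.\end{cases}
$$

*In every smooth bounded domain, $\mathcal B\subset\{x\in\overline\Omega:\mu(x)\le\bar\mu_n\}$. If $\min\mu>\bar\mu_n$, all solutions are global and bounded.*

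For $\tau=1$ and constant $\kappa$, let $\mu^*(\Omega)$ be the supremum of the constants $\mu$ for which some solution blows up in finite time. The two theorems immediately give:

**Corollary 3.** *There are absolute constants $c>0$ and $n_0$ such that*

$$
c\sqrt n\le\mu^*(\Omega)\le\bar\mu_n<\sqrt{n/2}
$$

*for every ball of dimension $n\ge3$, and for every smooth bounded domain if $3\le n\le9$ or $n\ge n_0$. In particular, $0<\mu^*(\Omega)\le3/8$ when $n=3$.*

Thus the planar theorem of [5] fails in every higher dimension, and Theorem 2 takes its place. Moreover, no fixed damping rate works in all dimensions, whereas $\mu=1$ does in the parabolic–elliptic system.

We do not determine the exact value of $\mu^*$, show that every smaller $\mu$ allows blow-up, or prove stability of the singularities.

Sections 3 and 4 construct self-similar solutions in cases (A) and (B). Section 5 places them in bounded domains. Section 6 proves Theorem 2. Auxiliary notation is local to each section.

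## 2. Profiles

In Sections 2–4, $\mu$ is constant, $k=n-2\ge1$, and a dot denotes $r\,d/dr$. A *profile* consists of smooth radial functions $U,V$ on $\mathbb R^n$ and a number $b$ solving

$$
\Delta U-\nabla\cdot(U\nabla V)-\mu U^2=U+\tfrac12\dot U,\qquad
\Delta V+U=\tfrac\tau2(b+\dot V), \tag{2.1}
$$

such that $U>0$, $r^2U$ has a positive finite limit at infinity, and $h:=-\dot V=b+O(1/r)$.

Integrating the second equation against $e^{-\tau r^2/4}$ shows that $b>0$. For $t<0$, the functions

$$
\bar u=|t|^{-1}U(x/\sqrt{|t|}),\qquad \bar v=V(x/\sqrt{|t|})-\tfrac b2\log|t|
$$

solve $\bar u_t=\Delta\bar u-\nabla\cdot(\bar u\nabla\bar v)-\mu\bar u^2$ and $\tau\bar v_t=\Delta\bar v+\bar u$. With $\rho=(|x|^2+|t|)^{1/2}$,

$$
\bar u\asymp\rho^{-2},\qquad|\nabla\bar v|\le C\rho^{-1},\qquad\bar v=-b\log\rho+O(1). \tag{2.2}
$$

Integration over balls turns (2.1) into a Volterra system for $(U,V')$. Hence $U(0)$ and $b$ determine a unique local *regular solution*, smooth at the origin and continuous in all parameters.

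## 3. Profiles for weak damping

**Proposition 4.** *For $3\le n\le9$ and $\tau>0$, a profile exists for all sufficiently small $\mu\ge0$.*

We match a concentrated steady state to a perturbation of the singular one, as was done for scalar problems in [2, 7, 13]. For the present system the key step is Lemma 5.

Put $f=r^2U$ and $g=r^{-k}\int_0^r(U-\frac{2\mu}kU^2)s^{n-1}ds$. Integrating the first equation of (2.1) over a ball, we obtain

$$
\begin{aligned}
\dot f&=(2-h)f+\tfrac{r^2}2(f-kg),& \dot g&=f-kg-\tfrac{2\mu}{kr^2}f^2,\\
\dot h&=f-kh+\tfrac{\tau r^2}2(h-b),&\dot b&=0.
\end{aligned} \tag{3.1}
$$

Conversely, (3.1) implies (2.1) for $r>0$. Let $X=(f-2k,\,g-2,\,h-2,\,b-2)$. For $\mu=0$,

$$
\dot X=(A+r^2B)X-X_1X_3e_1,
$$

where

$$
AX=(-2kX_3,\ X_1-kX_2,\ X_1-kX_3,\ 0),\qquad BX=\tfrac12\big(X_1-kX_2,\ 0,\ \tau(X_3-X_4),\ 0\big).
$$

The eigenvalues of $A$ are $0$, $-k$ and $-\alpha\pm i\omega$, with $\alpha=k/2$ and $\omega=\frac12\sqrt{k(8-k)}>0$. The matrix $B$ is diagonalizable, with eigenvalues $0,0,\frac12,\frac\tau2$.

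By the Frobenius method, the linear system

$$
\dot Y=(A+r^2B)Y \tag{3.2}
$$

has solutions $Y_\pm=r^{-\alpha\pm i\omega}\Phi_\pm(r^2)$ and $Y_0=\Phi_0(r^2)$. Here the $\Phi$'s are entire, $\Phi_\pm(0)$ are conjugate eigenvectors of $A$, and $\Phi_0(0)=e_4$. Let $\mathcal I$ be the three-dimensional space spanned by $\operatorname{Re}Y_+$, $\operatorname{Im}Y_+$ and $Y_0$.

### Exterior solutions

Set $q=f-kg$, $z=h-b$ and $G=q-2\mu f^2/(kr^2)$. Every solution of

$$
\begin{aligned}
g(r)&=g_\infty-\int_r^\infty G\,\frac{ds}s,\\
q(r)&=-\int_r^\infty e^{(r^2-s^2)/4}\big[(2-h)f-kG\big]\frac{ds}s,\\
z(r)&=-\int_r^\infty e^{\tau(r^2-s^2)/4}(f-kh)\frac{ds}s
\end{aligned}
$$

solves (3.1). The right-hand side is a smooth map of $(g,q,z)$ in the norm $\sup_{r\ge R}(|g|+r|q|+r|z|)$. For $(g_\infty,b,\mu)=(2,2,0)$ it fixes $(2,0,0)$, and its derivative there has norm $O(1/R)$.

Fix $R$ large. The implicit function theorem gives solutions $X^{\rm ext}$ on $[R,\infty)$, depending smoothly on $(g_\infty,b,\mu)$ near $(2,2,0)$. They satisfy $f>0$, $f\to kg_\infty$ and $h=b+O(1/r)$.

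Their derivatives in $(g_\infty,b)$ at the base point form a two-dimensional space $\mathcal E$ of solutions of (3.2). Each element of $\mathcal E$ has a limit as $r\to\infty$ and is determined by that limit.

**Lemma 5.** *$Y_0\notin\mathcal E$ and $\mathcal E\not\subset\mathcal I$.*

*Proof.* Complexify both spaces and set $\xi=r^2$, so that $dY/d\xi=\frac12(B+A/\xi)Y$. The monodromy $\mathcal MY(\xi)=Y(e^{2\pi i}\xi)$ fixes $Y_0$ and multiplies $Y_\pm$ by numbers of modulus $e^{\mp\pi\omega}\ne1$.

If either assertion fails, there is $0\ne Y\in\mathcal I$ with $Y,\mathcal MY\in\mathcal E$. In the first case take $Y=Y_0$. In the second, intersect the planes $\mathcal E$ and $\mathcal M^{-1}\mathcal E$ in $\mathcal I$.

Consider $Y$ on the sector $|\xi|\ge1$, $0\le\arg\xi\le2\pi$. It grows at most exponentially and has limits along both edges. On the rays $\arg\xi=2\pi/3$ and $4\pi/3$, the matrix $e^{B\xi/2}$ is bounded, so Gronwall's inequality gives at most polynomial growth of $Y$.

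The Phragmén–Lindelöf theorem on the three subsectors now gives polynomial growth throughout. A second application, on the whole sector, shows that $Y$ is bounded. By Lindelöf's theorem its two edge limits agree.

Thus $\mathcal MY-Y\in\mathcal E$ has limit zero, so $\mathcal MY=Y$, and $Y$ is a multiple of $Y_0$. Then $\Phi_0$ is a bounded entire function, hence equal to $e_4$. This is impossible because $Be_4\ne0$. ∎

### Interior solutions

**Lemma 6.** *Let $\mu=0$. There is $\zeta\in\mathbb C\setminus\{0\}$ with the following property. For small $\lambda>0$, the regular solution with $U(0)=\lambda^{-2}$ and $b=2+\lambda^\alpha\beta$ exists on $[0,R]$, has $U>0$, and satisfies*

$$
\lambda^{-\alpha}X(R)=\operatorname{Re}\big(\zeta\lambda^{-i\omega}Y_+(R)\big)+\beta Y_0(R)+o(1)
$$

*as $\lambda\to0$, uniformly for bounded $\beta$.*

*Proof.* The functions $X(\lambda r)$ converge locally uniformly to the function $X^\circ(r)$ given by the solution of

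$$
\dot f=(2-h)f,\qquad\dot h=f-kh,\qquad g=h,\qquad b=2,
$$

that is regular at $0$ with $f\sim r^2$. Here $\ell=\log(f/2k)$ solves the damped oscillator equation $\ddot\ell+k\dot\ell+2k(e^\ell-1)=0$. So $X^\circ$ is a nonconstant planar orbit converging to a hyperbolic focus. Consequently

$$
X^\circ(r)=\operatorname{Re}\big(\zeta r^{-\alpha+i\omega}\Phi_+(0)\big)+O(r^{-2\alpha})\quad(r\to\infty),\qquad\zeta\ne0.
$$

Put $D=\lambda^{-\alpha}X-\operatorname{Re}(\zeta\lambda^{-i\omega}Y_+)-\beta Y_0$ and $m(r)=r^\alpha|D(r)|$. For fixed large $L$ we have $m(L\lambda)\le CL^{-\alpha}+o(1)$.

We have $D_4=0$, and $\|e^{At}\|\le Ce^{-\alpha t}$ for $t\geq0$ on the subspace $\{X_4=0\}$. As long as $m\le1$ and $r\le R$, Duhamel's formula gives

$$
m(r)\le Cm(L\lambda)+C\int_{L\lambda}^r\Big(s^2m(s)+(\lambda/s)^\alpha\Big)\frac{ds}s .
$$

Hence $m\le CL^{-\alpha}+o(1)$ on $[L\lambda,R]$. In particular $|X|\le CL^{-\alpha}$ there, so $f>0$. Let $\lambda\to0$ and then $L\to\infty$. ∎

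*Proof of Proposition 4.* Take $\lambda=e^{-(\vartheta+2\pi j)/\omega}$ with $j\in\mathbb N$, and exterior parameters $(g_\infty,b)=(2,2)+\lambda^\alpha\eta$. Identify $\eta\in\mathbb R^2$ with the corresponding element of $\mathcal E$. For $\mu=0$ and $j\to\infty$, the mismatch $\lambda^{-\alpha}(X-X^{\rm ext})(R)\in\mathbb R^4$ converges locally uniformly to

$$
\Psi(\vartheta,\beta,\eta)=\big[\operatorname{Re}(\zeta e^{i\vartheta}Y_+)+\beta Y_0-\eta\big](R).
$$

By Lemma 5, $\mathcal E\cap\mathcal I$ is a line not containing $Y_0$. So $\Psi$ has a zero. There the range of $D\Psi$ contains $\mathcal E$, $Y_0$ and $\operatorname{Re}(i\zeta e^{i\vartheta}Y_+)$, and therefore also $\operatorname{Re}(\zeta e^{i\vartheta}Y_+)=\eta-\beta Y_0$. The range is thus $\mathcal I+\mathcal E=\mathbb R^4$.

Fix a large $j$. The mismatch has Brouwer degree $\pm1$ on a small ball around this zero. By continuous dependence, this degree and the positivity of $U$ persist for small $\mu$. A zero of the mismatch is a profile. ∎

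## 4. Profiles for strong damping

Let $\tau=1$, $\mu>1$, and

$$
\nu=\frac1{\mu-1},\qquad\delta=\frac{2\mu(\mu-1)}{n-2}.
$$

**Proposition 7.** *There is an absolute constant $\varepsilon_0>0$ such that a profile exists whenever $\delta,\nu\le\varepsilon_0$. In particular, one exists for $C_0\le\mu\le c_0\sqrt n$.*

We look for a collapsing shell near $r^2=2k(\mu-1)/\mu$, using a two-parameter shooting argument of Ważewski type. Throughout, $\delta$ and $\nu$ are small, constants are absolute, and $o(1)$ refers to $\delta,\nu\to0$.

### Rescaling

System (2.1) reads

$$
\ddot U+\big(k-\tfrac{r^2}2+h\big)\dot U=r^2U\big(1+(\mu-1)U+\tfrac{b-h}2\big),\qquad
\dot h+\big(k-\tfrac{r^2}2\big)h=r^2\big(U-\tfrac b2\big). \tag{4.1}
$$

Define $s\in\mathbb R$ by $r^2=\frac{2k(\mu-1)}\mu\,\theta$ with $\theta=e^{\delta\nu s}$. Set

$$
\sigma=1-\frac{\theta-1}\nu,\qquad w=\frac{\delta U}\nu,\qquad\omega=\frac{\delta h}2,\qquad c=\frac{\delta b}{2\nu},\qquad y=w-\omega+\delta+\nu c .
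$$

With $'=d/ds$, we obtain

$$
w''+(\sigma+\nu\omega)w'=\theta yw,\qquad\omega'+\sigma\omega=\theta(w-c),\qquad\sigma'=-\delta\theta. \tag{4.2}
$$

Put $P=w'/w$ and $\varphi=(\sigma-\theta)w+\sigma(\delta+\nu c)+\theta c$. Then

$$
P'=-P^2-(\sigma+\nu\omega)P+\theta y,\qquad\sigma y=\omega'+\varphi,\qquad y'+\sigma y=w'+\varphi. \tag{4.3}
$$

Regular solutions satisfy $(w,w',\omega)\to(a,0,0)$ as $s\to-\infty$. We take $0<a\le K:=100$ and $0\le c\le\delta^3$.

For $s\le0$ we have $\sigma\ge1\ge\theta$, so $\varphi>0$ while $w>0$. Initially $y>0$. By (4.2), $w'>0$ as long as $y>0$. By (4.3), $y$ cannot vanish while $w'\ge0$ and $\varphi>0$. Hence

$$
w'>0\quad\text{for }s\le0\text{, as long as the solution exists.} \tag{4.4}
$$

Define $s_1$ by $\sigma(s_1)=\frac12$. Call a regular solution *confined* if $0<w\le K$ on $(-\infty,s_1)$. For such a solution, (4.2) gives $-4c\le\omega\le4K$ and $|w'|\le C$ on $(-\infty,s_1]$.

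**Lemma 8.** *Every confined solution has the following properties.*

*(a) $w<K$ on $(-\infty,s_1]$.*

*(b) If $w(s_1)>0$ and $P(s_1)\le-\frac14$, then $w(s_1)<\delta^3$ and $|\omega(s_1)|\le4\delta^3$. If also $c=\delta^3$, then $\omega(s_1)<0$.*

*Proof.* **Step 1.** For each fixed $\sigma_0<1$, we claim that

$$
w,\ \omega=o(1)\quad\text{uniformly where }\tfrac12\le\sigma\le\sigma_0. \tag{4.5}
$$

Otherwise, translation and compactness give a nonzero bounded solution on $(-\infty,0]$ of

$$
w''+\sigma w'=(w-\omega)w,\qquad\omega'+\sigma\omega=w,\qquad w\ge0,
$$

with constant $\sigma\in[\frac12,1)$. If $w\equiv0$, boundedness forces $\omega\equiv0$. So $w>0$ on $(-\infty,0)$.

The function $P$ is bounded above, since otherwise its Riccati equation would blow up backwards in finite time. Thus $\Lambda_0=P+\sigma\log w-\omega/\sigma$ is bounded above, and

$$
\Lambda_0'=-P^2-(\sigma^{-1}-1)w .
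$$

It follows that $w$ is integrable near $-\infty$. Hence $\liminf_{s\to-\infty}\Lambda_0=-\infty$, which is impossible for a nonincreasing function.

**Step 2: proof of (a).** Suppose $w(s_*)=K$. By (4.4) and (4.5), $s_*\in(0,s_1)$, there is a first $s^*>s_*$ with $w(s^*)=1$, and $\delta s^*\le1-\sigma(s^*)=o(1)$.

On $[s_*,s^*]$ the function $P$ is bounded, $\sigma,\theta=1+o(1)$, and $\varphi\le C\delta$. Define

$$
\Lambda=P+\sigma\log w-\frac\theta\sigma\omega+\nu w-\frac\nu{2\theta}P^2 .
$$

Using (4.3) and $w-\omega-y=O(\delta)$, we find

$$
\Lambda'=-(1+O(\nu))P^2+\frac\theta\sigma\varphi+\nu P(w-\omega-y)+O(\delta)\le C\delta .
$$

At the maximum $s_*$ we have $P=0$ and $y\le0$, so $\omega\ge K$. Therefore

$$
P+\log w-\omega\le\log K-K+o(1)\quad\text{on }[s_*,s^*].
$$

Inserting this into (4.3) gives

$$
P'\le-P^2-2P+w+\log K-K+o(1)\le w-94 .
$$

From the first point after $s_*$ at which $w=50$, we thus have $P\le0$ and $P'\le-40$. So $(P^2)'\ge-80(\log w)'$, which yields $P(s^*)\le-10$.

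Beyond $s^*$ we have $w\le1$ and $P'\le-P^2+2|P|+2\le-P^2/2$. Hence $w$ vanishes by $s^*+\frac15<s_1$, a contradiction.

**Step 3: proof of (b).** Let $\sigma(s_2)=\frac34$, so that $s_1-s_2\ge1/(8\delta)$. On $[s_2,s_1]$, (4.5) shows that $P'\ge\frac1{16}+o(1)>0$ whenever $P=-\frac14$. Thus $P\le-\frac14$ on this whole interval, and $w(s)\le Ke^{-(s-s_2)/4}$. The equation for $\omega$ then gives

$$
-4c\le\omega(s_1)\le Ce^{-1/(32\delta)}-c/2 .
$$

This proves (b). ∎

### Shooting

For $s\ge s_1$, consider the region

$$
\mathcal R=\{\,w>0,\quad P<-\sigma_+/2,\quad|\omega|<\delta/4\,\},\qquad \sigma_+=\max(\sigma,0).
$$

A solution as in Lemma 8(b) starts in $\mathcal R$ or on its $P$-face. While it remains in $\mathcal R$, the function $w$ decreases, $|w-c|\le\delta^3$ and $y\ge3\delta/4$. In particular, it cannot cease to exist there. Every face that it reaches is crossed strictly outwards:

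- At $w=0$ we have $w'<0$, by uniqueness for the linear equation for $w$.
- At $P=-\sigma_+/2$ we have $P'\ge\frac34\theta\delta-\frac1{16}\nu\delta>\frac12\theta\delta=\frac12|\sigma'|$.
- The faces $\omega=\pm\delta/4$ cannot be reached while $\sigma\ge-\delta$. That interval has length at most $1/\delta$, and on it $|\omega|'\le\delta|\omega|+2\delta^3$, so $|\omega|\le C\delta^2$. For $\sigma\le-\delta$ these faces are crossed outwards, because $|\sigma|\delta/4>(2+|\sigma|)\delta^3\ge\theta|w-c|$.

**Claim.** Some such solution stays in $\mathcal R$ for all $s\ge s_1$.

Suppose not. For $a=0$ we have $w\equiv0$, $\omega\le0$ and $y\ge\delta$. We can therefore choose $a_0>0$ so small that, for $a=a_0$ and all $c\in[0,\delta^3]$, we have $w<K$ and $y>0$, hence $w'>0$, on $(-\infty,s_1]$.

Let $\mathcal D=[a_0,K]\times[0,\delta^3]$. Let $\mathcal G\subset\mathcal D$ be the set of $(a,c)$ whose solution is confined and has $w(s_1)>0$. By Lemma 8(a), $\mathcal G$ is relatively open. Solutions with parameters in $\overline{\mathcal G}\setminus\mathcal G$ are confined and have $w(s_1)=0>w'(s_1)$.

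Define $\Phi:\mathcal D\to[-1,1]$ as follows:

- Outside $\mathcal G$, put $\Phi=-1$.
- In $\mathcal G$, put $\Phi=1$ if $P(s_1)\ge-\frac14$.
- Otherwise, let $\Phi$ be the value of $2e^{P+\sigma_+/2}-1$ at the first exit from $\mathcal R$, interpreted as $-1$ if $w=0$ there.

The strict crossings make the exit point continuous in the parameters. Near parameters with $P(s_1)=-\frac14$ we have $\Phi=1$. Near $\overline{\mathcal G}\setminus\mathcal G$ we have $\Phi=-1$. So $\Phi$ is continuous.

It equals $1$ for $a=a_0$ and, by (4.4), $-1$ for $a=K$. Its zero set therefore contains a connected set joining the edges $c=0$ and $c=\delta^3$. On this set, the exit is through $\omega=\pm\delta/4$, and the sign is constant by continuity.

For $c=0$ we have $\omega>0$. For $c=\delta^3$ we have $\omega(s_1)<0$ and $w<c$ in $\mathcal R$, so $\omega$ stays negative. This contradiction proves the claim.

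### Behaviour at infinity

For the trapped solution and large $r$ we have $|h|<\frac12$, $p:=-\dot U/U>0$, and

$$
Y:=y/\delta=1+(\mu-1)U+\tfrac{b-h}2\in[\tfrac34,2].
$$

By (4.1),

$$
\dot p=p^2-(k+h)p+\tfrac{r^2}2(p-2Y).
$$

For large $r$, a value $p\le1$ would force $p$ to become negative, and a value $p\ge5$ would force it to blow up. So $1<p<5$, and $U=O(1/r)$.

By variation of constants, a bounded solution of $\dot z=\frac{r^2}2z+O(r)$ is $O(1/r)$. Applied to $z=h-b$, this gives $h=b+O(1/r)$ and $Y=1+O(1/r)$. Applied next to $z=p-2$, it shows that $r^2U$ has a positive finite limit. This proves Proposition 7. ∎

## 5. From profiles to bounded domains

We show that every profile produces blow-up in (1.1). As in the finite-codimension constructions of [2, 3], we remove unstable modes by adjusting the data. No knowledge of the spectrum is needed.

We work on the time interval $[-T,0)$ with $T\le1$. For pairs $z=(\phi,\psi)$ and triples $\mathbf F=(F,f,e)$, where $F$ is a vector field, write

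$$
\mathcal Hz=(\phi_t-\Delta\phi,\ \tau\psi_t-\Delta\psi),\qquad D\mathbf F=(\nabla\cdot F+f,\ e).
$$

The functions $z$, $\nabla\psi$ and $\mathbf F$ are taken continuous, and solutions are understood through Duhamel's formula. For $\delta\in(0,\frac12)$ and $\sigma=(1-\delta)/2$, define on $\mathbb R^n\times[-T,0)$

$$
\|z\|=\sup\big(\rho^{2-\delta}|\phi|+\rho^{1-\delta}|\nabla\psi|+|\psi|\big),\qquad
[\mathbf F]=\sup|t|^\sigma\big(\rho^2|F|+\rho^3|f|+\rho|e|\big).
$$

Given a profile, put $\mathcal Lz=(-\phi\nabla\bar v-\bar u\nabla\psi,\ -2\mu\bar u\phi,\ \phi)$.

**Lemma 9.** *For all but countably many $\delta\in(0,\frac12)$, there are a constant $C$ and a finite-dimensional space $E_0\subset C_c^\infty(\mathbb R^n)^2$ with the following property. For every $T\le1$, there is a linear map $\mathbf F\mapsto z$ such that*

$$
\mathcal Hz=D(\mathcal Lz+\mathbf F),\qquad z(x,-T)=(T^{-1}\phi_0,\psi_0)(x/\sqrt T),
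$$

*where $(\phi_0,\psi_0)\in E_0$ and $\|z\|+\|(\phi_0,\psi_0)\|_{E_0}\le C[\mathbf F]$.*

*Proof.* By scaling, we may assume $T=1$. Let $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $E$ be the Banach space of continuous pairs $(\phi,\nabla\psi)$ for which $\langle x\rangle|\phi|+|\nabla\psi|$ vanishes at infinity, normed by the supremum of this quantity. Pairs with $\phi,\psi\in C_c^\infty$ are dense in $E$.

For $\ell\in(0,1)$, define $S:E\to E$ by solving the homogeneous system from $t=-1$ to $t=-\ell^2$, then rescaling to $(\ell^2\phi(\ell x),\,\ell(\nabla\psi)(\ell x))$. Let $S_0$ be the same operator for $\mathcal Hz=0$. Since $\langle\ell x\rangle\ge\ell\langle x\rangle$, we have $\|S_0\|\le C\ell$ with $C$ independent of $\ell$. Fix $\ell$ so that $\|S_0\|\le\ell^{1/2}$.

For data in the unit ball of $E$, the components of $\mathcal Lz$ are $O(\langle x\rangle^{-2})$, $O(\langle x\rangle^{-3})$ and $O(\langle x\rangle^{-1})$ on this time interval. Their Duhamel contributions to $\phi$ and $\nabla\psi$ are uniformly Hölder continuous, and are $O(\langle x\rangle^{-2})$ and $O(\langle x\rangle^{-1})$ respectively. By Arzelà–Ascoli, $S-S_0$ is compact.

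Outside the disc of radius $\ell^{1/2}$, the spectrum of $S$ therefore consists of isolated eigenvalues of finite multiplicity. Choose $\delta$ so that none has modulus $\ell^\delta$. Let $\Pi$ be the finite-rank spectral projection for those of larger modulus. By density, there is a space $E_0$ of compactly supported smooth pairs that $\Pi$ maps bijectively onto $\Pi E$.

By self-similarity, the rescaled states $Z_j$ of the forced solution at the times $-\ell^{2j}$ satisfy

$$
Z_{j+1}=SZ_j+G_j,\qquad\|G_j\|_E\le C\ell^{j\delta}[\mathbf F],
$$

where $G_j$ depends only on $\mathbf F$, and linearly. Choose $Z_0\in E_0$ with

$$
\Pi Z_0=-\sum_{j\ge0}(S|_{\Pi E})^{-j-1}\Pi G_j .
$$

Summing geometric series on $\Pi E$ and on $\ker\Pi$ gives $\|Z_j\|_E\le C\ell^{j\delta}[\mathbf F]$. In the original variables, this yields $\rho|\phi|+|\nabla\psi|\le C|t|^{-\sigma}[\mathbf F]$. Hence $[\mathcal Lz]\le C[\mathbf F]$.

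Finally, let $\Gamma$ be a heat kernel, $l\in\{0,1\}$, and $2-l<a+2\sigma<n+2$. Then

$$
\int_{-\infty}^t\!\int|\nabla^l\Gamma(x-x',t-t')|\,|t'|^{-\sigma}\rho(x',t')^{-a}\,dx'dt'\le C\rho(x,t)^{2-l-a-2\sigma}.
$$

To see this, scale to $\rho(x,t)=1$. The regions $\rho(x',t')<\frac12$ and $\rho(x',t')>2$ give convergent dyadic sums. The remaining region is controlled because $l/2+\sigma<1$.

Apply this to $\mathcal Lz+\mathbf F$ with $(l,a)=(1,2),(0,3),(1,1)$ to obtain the bounds for $\phi$ and $\nabla\psi$. The bound for $\psi$ follows from $|\phi|+|e|\le C|t|^{\delta/2-1}[\mathbf F]$. ∎

### Proof of Theorem 1(i)

Propositions 4 and 7 provide self-similar solutions $\bar{\mathbf u}_i=(\bar u_i,\bar v_i)$ centred at $x_i$, with damping $\mu_i=\mu(x_i)$. Let $\rho_i=(|x-x_i|^2+|t|)^{1/2}$. Adding constants, we arrange that $\bar v_i\ge1$ where $\rho_i\le2$. Choose $\delta$ so that Lemma 9 applies to each profile and $\mu\in C^{2\delta}(\overline\Omega)$.

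Take $\varepsilon<\frac13$ so that the closed balls $\overline B_{3\varepsilon}(x_i)$ are disjoint and lie in $\Omega$. Choose cutoffs with values in $[0,1]$:

- $\chi_i\in C_c^\infty(B_{2\varepsilon}(x_i))$, equal to $1$ on $B_\varepsilon(x_i)$;
- $\tilde\chi_i\in C_c^\infty(B_{3\varepsilon}(x_i))$, equal to $1$ on $B_{2\varepsilon}(x_i)$.

Fix any smooth nonnegative pair $(u_*,v_*)$ satisfying the Neumann conditions. For $\mathbf u=(u,v)$, put

$$
\mathcal N(\mathbf u)=(-u\nabla v,\ \kappa u-\mu u^2,\ u-v),\qquad \mathcal N_i(\mathbf u)=(-u\nabla v,\ -\mu_iu^2,\ u).
$$

We seek $\mathbf u=\mathbf u_0+\sum_{i\ge1}\chi_i\mathbf u_i$, where

$$
\mathcal H\mathbf u_i=D\big\{\mathcal N_i(\mathbf u_i)+\tilde\chi_i\big(\mathcal N(\mathbf u)-\mathcal N_i(\mathbf u_i)\big)\big\}\quad\text{in }\mathbb R^n, \tag{5.1}
$$

$$
\mathcal H\mathbf u_0=\Big(1-\sum\chi_i\Big)D\mathcal N(\mathbf u)+\sum\big(2\nabla\chi_i\cdot\nabla\mathbf u_i+\mathbf u_i\Delta\chi_i\big)\quad\text{in }\Omega. \tag{5.2}
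$$

In (5.2) we impose no-flux conditions and the initial value $(u_*,v_*)$. Together these equations give $\mathcal H\mathbf u=D\mathcal N(\mathbf u)$, which is (1.1).

Write $\mathbf u_i=\bar{\mathbf u}_i+z_i$ for $0\le i\le N$, where $\bar{\mathbf u}_0$ is the free Neumann evolution of $(u_*,v_*)$. We work in the set where $\|z_i\|\le1$ for $i\ge1$, and where the components $(\phi,\psi)$ of $z_0$ satisfy $\sup(|\phi|+|\psi|+|\nabla\psi|)\le1$. Constants may depend on $\varepsilon$, but not on $T$.

**Inner equations.** Equation (5.1) has the form in Lemma 9, with

$$
\mathbf F_i=(-\phi_i\nabla\psi_i,\,-\mu_i\phi_i^2,\,0)+\tilde\chi_i\big(\mathcal N(\mathbf u)-\mathcal N_i(\mathbf u_i)\big).
$$

On $B_{3\varepsilon}(x_i)$, the functions $u-u_i$, $v-v_i$ and $\nabla(v-v_i)$ are bounded, and $|\mu-\mu_i|\le C\rho_i^{2\delta}$. By (2.2), the components of $\mathbf F_i$ are therefore

$$
O(\rho_i^{2\delta-3}),\qquad O(\rho_i^{2\delta-4}),\qquad O(\rho_i^{2\delta-2}). \tag{5.3}
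$$

Thus $[\mathbf F_i]\le C\sup|t|^\sigma\rho_i^{2\delta-1}\le CT^{\delta/2}$. The same estimates on differences give a Lipschitz constant $CT^{\delta/2}$.

**Outer equation.** The right side of (5.2) vanishes near each $x_i$. By the product rule it equals $D\mathbf F_0$, where $\mathbf F_0$ is bounded and Lipschitz in the unknowns. The Neumann heat kernel $\Gamma_\Omega$ satisfies the classical estimate

$$
\sup_x\int_\Omega\big(|\nabla_x\Gamma_\Omega|+|\nabla_{x'}\Gamma_\Omega|\big)(x,x',t)\,dx'\le Ct^{-1/2}
$$

on bounded time intervals. So the resulting map for $z_0$ has size and Lipschitz constant $O(T^{1/2})$.

**Conclusion.** For small $T$, the contraction principle gives a solution with $\|z_i\|=O(T^{\delta/2})$.

Its initial data are smooth. They are also nonnegative: the rescaled corrections are small elements of a fixed finite-dimensional subspace of $C_c^\infty$, while $U_i>0$ and $\bar v_i\ge1$ on the support of $\chi_i$.

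On compact subintervals of $[-T,0)$, the pair $\mathbf u$ is a weak solution with $u$, $v$ and $\nabla v$ bounded. It therefore satisfies the Neumann Duhamel formula, and by Gronwall's inequality it coincides with the classical solution.

The function $u$ is bounded away from the points $x_i$, and $u=\bar u_i+O(\rho_i^{\delta-2})$ near $x_i$. After a shift in time, this gives the stated blow-up set and asymptotics.

Finally, the data differ from $(u_*,v_*)$ only in the balls $B_{2\varepsilon}(x_i)$. There $|u_i|\le C\rho_i^{-2}$, $|\nabla v_i|\le C\rho_i^{-1}$ and $|v_i|\le C(1+|\log\rho_i|)$, with $C$ independent of $\varepsilon$. The difference thus tends to zero in $L^p\times W^{1,q}$ as $\varepsilon\to0$, if $p<n/2$ and $q<n$. This proves density. ∎

### Proof of Theorem 1(ii)

Let $\Omega=B_R(0)$. Write $x=(x',x'')\in\mathbb R^{n-2}\times\mathbb R^2$ and $y=(|x'|-R/2,\,x'')\in\mathbb R^3$. On functions of $y$,

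$$
\Delta_x=\Delta_y+\beta\cdot\nabla_y,\qquad\beta=\frac{n-3}{y_1+R/2}\,e_1 .
$$

The field $\beta$ is smooth near $y=0$.

Repeat the construction with one three-dimensional profile centred at $y=0$. Solve (5.1) in $y\in\mathbb R^3$, and (5.2) among functions on $\Omega$ invariant under rotations of $x'$. To account for $\beta$, add to $\mathbf F_1$ the triple

$$
\tilde\chi_1\big(\beta u_1,\ -u_1\nabla\cdot\beta-u\,\beta\cdot\nabla v,\ \beta\cdot\nabla v_1\big).
$$

Then, in the $x$ variables, $\mathcal H\mathbf u_1=D\mathcal N(\mathbf u)$ on the support of $\chi_1$, as required. The new components are $O(\rho^{-2})$, $O(\rho^{-3})$ and $O(\rho^{-1})$, so (5.3) and the Lipschitz estimates still hold. The resulting solution blows up exactly on the sphere $\{y=0\}$. ∎

## 6. Proof of Theorem 2

We integrate a variant of Winkler's quantity $u+\frac12|\nabla v|^2$ [18] against a backward heat kernel, in the spirit of [6, 15]. The gain comes from the last inequality of the following lemma.

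Let $G=(4\pi s)^{-n/2}e^{-|x-\xi|^2/4s}$ and $L=\Delta-\frac{x-\xi}{2s}\cdot\nabla$. In this section, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(G\,dx)$.

**Lemma 10.** *For $n\geq2$ and compactly supported $w\in H^2(\mathbb R^n)$,*

$$
\|Lw\|^2=\|D^2w\|^2+\frac1{2s}\|\nabla w\|^2,\qquad
\Big\|\frac{|x-\xi|}s\nabla w\Big\|\le C_n\|Lw\|,\qquad
\|\Delta w\|^2\le\frac n2\|Lw\|^2 .
$$

*Proof.* Scale to $2s=1$ and $\xi=0$. The identity is the integrated Bochner formula. The first inequality follows from it and the Gaussian estimate $\||x|f\|\le C_n(\|f\|+\|\nabla f\|)$.

On the space of Hermite polynomials of degree $j$ we have $L=-j$, and $\Delta$ maps this space into the one of degree $j-2$. Let $\beta_j$ be the squared norm of this map. Since $[\Delta,\Delta^*]=-4L+2n$, we have $\beta_{j+2}=\beta_j+4j+2n$, with $\beta_0=\beta_1=0$. Hence $\beta_j\le j(j+n-2)\le\frac n2j^2$ for $j\ge2$. Orthogonality completes the proof. ∎

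Let $\mu(x_0)>m>\bar\mu_n$. Put $\lambda=1$ if $n\le8$, and $\lambda=\sqrt{n/2}-1$ otherwise. Then

$$
4m\lambda>\big(|\lambda-1|+\sqrt{n/2}\big)^2. \tag{6.1}
$$

**Step 1: localization.** Move $x_0$ to the origin. If $x_0\in\partial\Omega$, use boundary normal coordinates and reflect evenly. In either case, on a ball around $0$,

$$
Ju_t=\nabla\cdot\big(A(\nabla u-u\nabla v)\big)+J(\kappa u-\mu u^2),\qquad Jv_t=\nabla\cdot(A\nabla v)+J(u-v).
$$

Here $J$ and the symmetric matrix $A$ are Lipschitz, with $J(0)=1$ and $A(0)=I$.

Let $T<\infty$ be at most the maximal existence time. Take $\varrho<\min(1,\sqrt T)$ small, with $J\mu\ge m$ on $B_{4\varrho}$. Set

$$
H(t)=\int_{B_{2\varrho}}\big(1+u^2+v^2+|\nabla v|^2\big)dx,\qquad Q=\int_{T-\varrho^2}^TH\,dt .
$$

Then $Q<\infty$. Indeed, integrating (1.1) bounds $u$ and $v$ in $L^\infty(0,T;L^1)$, and $\mu u^2$ in $L^1(\Omega\times(0,T))$. So on $B_{4\varrho}$, the integrable function $v$ solves a linear parabolic equation with an $L^2$ source. Subtract the energy solution with that source and zero initial and boundary values. The remainder is controlled by local boundedness and Caccioppoli's inequality.

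Below, $C$ is independent of $\varrho$, $T$ and the solution, while $C_\varrho$ may also depend on $\varrho$.

**Step 2: almost monotonicity.** Fix $\xi\in B_{\varrho/2}$, $t_0\in[T-\varrho^2/4,T)$ and $0<r\le\varrho/2$. For $t\in[T-\varrho^2/2,t_0]$, put $s=t_0+r^2-t\le\varrho^2$. Then $G_t=-\Delta G$.

Let $\chi\in C_c^\infty(B_{2\varrho})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_\varrho$. Put $q=\chi u$ and $w=\chi v$.

On $B_{2\varrho}\setminus B_\varrho$, the kernel $G$ and its derivatives are bounded by $C_\varrho$. On $B_\varrho$,

$$
|JG_t+\nabla\cdot(A\nabla G)|\le C\big(\varrho|D^2G|+|\nabla G|\big).
$$

After division by $G$, the right side has weighted norm at most $C\varrho/s$. Testing the first equation by $\chi G$ and using Lemma 10, we get

$$
\frac d{dt}\int JqG\le\langle q,(L-\Delta)w\rangle-m\|q\|^2+C\varrho\|q\|\Big(\|Lw\|+\frac1s\Big)+C_\varrho H .
$$

The second equation gives $w_t=\Delta w-w+q+\mathcal R$, where

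$$
\|\mathcal R\|\le C\varrho\|D^2w\|+C\|\nabla w\|+C_\varrho H^{1/2}\le C\varrho\|Lw\|+C_\varrho H^{1/2}.
$$

Bochner's identity then yields

$$
\frac d{dt}\,\frac12\|\nabla w\|^2\le-\|D^2w\|^2-\langle q,Lw\rangle+C\varrho\|Lw\|^2+C_\varrho H .
$$

Define

$$
\mathcal F(t)=s\int\Big(Jq+\frac\lambda2|\nabla w|^2\Big)G\,dx .
$$

Since $s\|D^2w\|^2+\frac12\|\nabla w\|^2=s\|Lw\|^2$, the two inequalities give

$$
\begin{aligned}
\mathcal F'\le{}&-\int JqG-s\Big(m\|q\|^2+\lambda\|Lw\|^2+\langle q,(\lambda-1)Lw+\Delta w\rangle\Big)\\
&+C\varrho s\big(\|q\|^2+\|Lw\|^2\big)+\frac{C\varrho}s+C_\varrho sH .
\end{aligned}
$$

By Lemma 10 and (6.1), the quadratic form in the first line is bounded below by a positive multiple of $\|q\|^2+\|Lw\|^2$. So there is $\eta\in(0,1)$, independent of $\varrho$, such that for small $\varrho$

$$
\mathcal F'\le-\frac\eta s\mathcal F+\frac{C\varrho}s+C_\varrho sH .
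$$

Choose $t_1\in[T-\varrho^2/2,\,T-\varrho^2/3]$ with $H(t_1)\le6Q/\varrho^2$. Integrating $(s^{-\eta}\mathcal F)'$ from $t_1$ to $t_0$ gives

$$
r^{2-n}\int_{B_r(\xi)}\big(u+|\nabla v|^2\big)(x,t_0)\,dx\le C\mathcal F(t_0)\le C\varrho+C_\varrho Q\,r^{2\eta}. \tag{6.2}
$$

**Step 3: a pointwise bound.** Let $M=(u+|\nabla v|^2)^{1/2}$ and

$$
d(x,t)=\min\big\{\varrho/2-|x|,\ (t-T+\varrho^2/4)^{1/2}\big\}.
$$

For $T'<T$, let $(\xi,t_0)$ maximize $dM$ over $\overline B_{\varrho/2}\times[T-\varrho^2/4,T']$. Suppose the maximum is at least $4$, and set $r=1/M(\xi,t_0)$. Then $M\le2/r$ on $B_{2r}(\xi)\times[t_0-4r^2,t_0]$.

Rescale this cylinder parabolically by the factor $r$, and consider $r^2u$ and $e^{t-t_0}v$. The first function is bounded and solves a divergence-form equation with bounded coefficients. The second has bounded gradient and solves an equation with Lipschitz coefficients, bounded source and no zeroth-order term. Testing that equation with a cutoff shows that its oscillation is bounded.

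The De Giorgi–Nash estimate and interior $W^{2,1}_p$ estimates now give a Hölder bound for the rescaled function $r^2M^2$, independent of $\varrho$ and $r$. This function equals $1$ at $(\xi,t_0)$. So the left side of (6.2) is at least a constant $c_1>0$ independent of $\varrho$.

Fix $\varrho$ with $C\varrho<c_1/2$. Then (6.2) gives $r\ge r_0(\varrho,Q)>0$. In every case, $dM\le\max\{4,\varrho/r_0\}$. Letting $T'\to T$, we obtain

$$
u+|\nabla v|^2\le C(\varrho,Q)\quad\text{on }B_{\varrho/4}\times[T-\varrho^2/8,T). \tag{6.3}
$$

Hence $x_0\notin\mathcal B$.

If $\min\mu>\bar\mu_n$, compactness of $\overline\Omega$ shows that the solution is global. Integrating the first equation then bounds $\int_\Omega u$ and $\int_{T-1}^T\int_\Omega u^2$ uniformly for $T\ge1$. Testing the second equation by $v$ bounds $Q$ uniformly as well. Estimate (6.3) and a finite covering of $\overline\Omega$ give boundedness for all time. ∎

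## References

1. N. Bellomo, A. Bellouquid, Y. Tao, M. Winkler, *Toward a mathematical theory of Keller–Segel models of pattern formation in biological tissues*, Math. Models Methods Appl. Sci. 25 (2015).
2. C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy super critical heat equation*, Mem. Amer. Math. Soc. 260 (2019).
3. C. Collot, K. Zhang, *On the stability of Type I self-similar blowups for the Keller–Segel system in three dimensions and higher*, arXiv:2406.11358.
4. M. Fuest, *Approaching optimality in blow-up results for Keller–Segel systems with logistic-type dampening*, NoDEA 28 (2021).
5. M. Fuest, J. Lankeit, M. Mizukami, *Location of blow-up points in fully parabolic chemotaxis systems with spatially heterogeneous logistic source*, arXiv preprint (2024).
6. Y. Giga, R. V. Kohn, *Asymptotically self-similar blow-up of semilinear heat equations*, Comm. Pure Appl. Math. 38 (1985).
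7. M. A. Herrero, E. Medina, J. J. L. Velázquez, *Self-similar blow-up for a reaction-diffusion system*, J. Comput. Appl. Math. 97 (1998).
8. J. Jiang, *An explicit logistic damping criterion for boundedness in a fully parabolic Keller–Segel system*, arXiv:2608.03869.
9. K. Kang, A. Stevens, *Blowup and global solutions in a chemotaxis-growth system*, Nonlinear Anal. 135 (2016).
10. J. Lankeit, *Eventual smoothness and asymptotics in a three-dimensional chemotaxis system with logistic source*, J. Differential Equations 258 (2015).
11. J. Liu, Y. Wang, T. Zhou, *Finite time blowup for Keller–Segel equation with logistic damping in three dimensions*, arXiv:2504.12231.
12. M. Mizukami, *Existence of blow-up solutions to a chemotaxis system with logistic term*, talk abstract, ICMS (2026).
13. V. T. Nguyen, Z.-A. Wang, K. Zhang, *Infinitely many self-similar blow-up profiles for the Keller–Segel system in dimensions 3 to 9*, arXiv:2503.02263.
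14. K. Osaki, T. Tsujikawa, A. Yagi, M. Mimura, *Exponential attractor for a chemotaxis-growth system of equations*, Nonlinear Anal. 51 (2002).
15. M. Struwe, *On the evolution of harmonic maps in higher dimensions*, J. Differential Geom. 28 (1988).
16. H. Tang, J. Zheng, Y. Ke, *Eventual smoothness and sharp asymptotics in a four-dimensional Keller–Segel system with quadratic logistic degradation*, arXiv:2611.40676.
17. J. I. Tello, M. Winkler, *A chemotaxis system with logistic source*, Comm. Partial Differential Equations 32 (2007).
18. M. Winkler, *Boundedness in the higher-dimensional parabolic-parabolic chemotaxis system with logistic source*, Comm. Partial Differential Equations 35 (2010).
19. M. Winkler, *Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller–Segel system*, J. Math. Pures Appl. 100 (2013).
20. M. Winkler, *Emergence of large population densities despite logistic growth restrictions in fully parabolic chemotaxis systems*, Discrete Contin. Dyn. Syst. Ser. B 22 (2017).
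21. M. Winkler, *Finite-time blow-up in low-dimensional Keller–Segel systems with logistic-type superlinear degradation*, Z. Angew. Math. Phys. 69 (2018).
22. T. Xiang, *How strong a logistic damping can prevent blow-up for the minimal Keller–Segel chemotaxis system?*, J. Math. Anal. Appl. 459 (2018).
23. J. Zheng, Y. Li, G. Bao, X. Zou, *A new result for global existence and boundedness of solutions to a parabolic–parabolic Keller–Segel system with logistic source*, J. Math. Anal. Appl. 462 (2018).
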